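\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\A}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\sM}{\mathsf M}
\newcommand{\sR}{\mathsf R}
\newcommand{\jb}[1]{\langle #1\rangle}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}

\title{Landau damping in finite regularity\\ on negatively curved manifolds with Newton's method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On the flat torus, plasma echoes confine the theory of nonlinear Landau damping to perturbations of Gevrey regularity. When the geodesic flow is chaotic, finite regularity is known to suffice for smooth interaction kernels and small data containing no slow particles. The Coulomb interaction, slow particles and nontrivial equilibria have remained open. We treat all three on every closed negatively curved manifold of dimension $d\ge3$. For small $C^{d+9}$ perturbations of a Penrose stable equilibrium of the Vlasov--Poisson system, the field decays like $t^{-d}$ and the distribution function converges weakly to an equilibrium. In the repulsive case every nonincreasing equilibrium, and in particular every Maxwellian, is Penrose stable. The decay rate is attained on every closed hyperbolic three-manifold.
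\end{abstract}

\section{Introduction}

The Vlasov equation describes a population of particles moving in the force field that they themselves generate. A given field transports the density by a linear transfer operator, and the density in turn determines the field. Landau damping is the decay of this field in the absence of collisions. On the flat torus it was proved by Mouhot and Villani \cite{MV} for analytic and Gevrey perturbations of stable equilibria; see also \cite{BMM16}. It fails in low regularity \cite{LZ}, and chains of plasma echoes prevent the theorem from extending to Sobolev spaces \cite{Bed}; see \cite{Luo} for recent work on such chains. In the whole space, dispersion makes finite regularity sufficient for screened interactions \cite{BMM18,HNR} and near the Poisson equilibrium \cite{IPWW,IN}.

On a closed negatively curved manifold nothing disperses, but free motion at a fixed speed is exponentially mixing \cite{Liv}. In discrete time, mixing is known to give convergence to equilibrium under weak mean-field coupling \cite{Kel,BLS}. The counterpart for the Vlasov equation is due to Chaubet, Han-Kwan and Rivi\`ere \cite{CHR}, and is the closest work to ours. On Anosov manifolds they prove exponential damping for a \emph{smooth} interaction kernel and \emph{small} data supported \emph{away from zero velocity}. In \cite[\S1.4]{CHR} they leave open the Poisson interaction, the removal of the support condition, and the question of which nontrivial equilibria are stable. A plasma near a Maxwellian involves all three. The difficulties reinforce one another. Mixing estimates lose derivatives, which the Poisson equation does not give back in unlimited supply. Trading derivatives for powers of time is harmless when the decay is exponential, but at time $t$ the particles of speed less than $1/t$ have not yet mixed, so the decay is only polynomial.

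Our approach rests on two ideas with counterparts in the work of Bahsoun, Froyland and Phalempin \cite{BFP} on computing fixed points of self-consistent transfer operators. The first is to regularise with a positive kernel. Their Fej\'er operator is an average of translations, and so leaves the a priori estimates intact. Here we average over small Hamiltonian kicks, which preserve the class of flows for which we have estimates. Averaging over kicks gives mixing bounds for the nonlinearly evolved state that are uniform in its age and in the speed (Lemma \ref{lem:mix}). The second idea is to compute the Fr\'echet derivative of the self-consistent operator, bound its resolvent, and, following \cite{BFP}, use Newton's method. This removes the need for a small equilibrium. We freeze the derivative at the equilibrium and obtain a fixed point of the resulting Newton map by compactness. A different Newton scheme underlies \cite{MV}.

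The a priori estimates come from labelling a trajectory by its two endpoints in the universal cover. These coordinates are related to the pinning coordinates of hyperbolic dynamics \cite{Rugh} and to the change of variables used for dispersive estimates in \cite{BD,HNR}. As in \cite{CHR}, we combine a decaying low norm with a growing high norm.

Section \ref{sec:main} states the results, of which Theorem \ref{thm:main} is the main one. Section \ref{sec:apriori} contains the estimates for a prescribed potential. In Section \ref{sec:newton} we prove Fr\'echet differentiability (Proposition \ref{prop:frechet}) and the resolvent bound (Proposition \ref{prop:res}), and construct the solution. In Section \ref{sec:examples} we verify the stability condition for monotone equilibria and show that the rate cannot be improved in general.

\section{Summary of the main results}\label{sec:main}

We introduce the equation as a fixed point problem in \S\ref{sec:setting} and state the theorems in \S\ref{sec:results}.

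\subsection{The self-consistent operator}\label{sec:setting}

Let $M$ be a smooth closed connected Riemannian manifold of dimension $d\ge3$ with sectional curvature at most $-\lambda_0^2<0$. Let $\varphi_t$ be the geodesic flow on $TM$ and $\X$ its generator. Integrals over $TM$ are taken with respect to the Liouville measure $dx\,dv$, and functions on $M$ are identified with their lifts to $TM$. We write $\|\cdot\|_\alpha$ for the $C^\alpha$ norm and $\jb t=1+t$. The Vlasov--Poisson system is
\begin{equation}\label{eq:VP}
\partial_tf+\X f-\nabla\Phi\cdot\nabla_vf=0,\qquad \Phi=G\int_{T_xM}f\,dv,\qquad f(0)=\mu+h_0 .
\end{equation}
Here $G=\pm(-\Delta)^{-1}$ on functions of zero mean and $G1=0$. The sign $+$ is the repulsive case.

Fix $a>0$. The equilibrium $\mu=\mu(|v|)$ is a smooth radial function on $\R^d$, each of whose derivatives (including $\mu$ itself) is $O(e^{-a|v|^2})$. The size of the perturbation $h_0\in C^{d+9}(TM)$ is
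\[
\eps:=\max_{0\le j\le d+9}\ \sup_{TM}\ e^{a|v|^2}|\nabla^jh_0|,
\]
with derivatives taken in the Sasaki metric.

For a prescribed potential $\Phi(t,x)$, let $Z_{s,t}$ be the volume preserving flow on $TM$, from time $s$ to time $t$, of the equation $\nabla_s\dot X=-\nabla\Phi(s,X)$. Put $f(t)=(\mu+h_0)\circ Z_{t,0}$ and $h=f-\mu$. Then
\begin{equation}\label{eq:duh}
h(t)=h_0\circ Z_{t,0}+\int_0^t(\nabla\Phi(s)\cdot\nabla_v\mu)\circ Z_{t,s}\,ds .
\end{equation}
Set $\rho[\Phi](t,x)=\int_{T_xM}h(t)\,dv$. Solutions of \eqref{eq:VP} are the fixed points of the \emph{self-consistent operator} $\Phi\mapsto G\rho[\Phi]$.

For a radial function $F(|v|)$ and a function $u$ on $M$, define the response
\[
K_F(\tau)u=\int_{T_xM}(\nabla u\cdot\nabla_vF)\circ\varphi_{-\tau}\,dv,\qquad K=K_\mu,\qquad K*\Phi(t)=\int_0^tK(t-s)\Phi(s)\,ds .
\]
By \eqref{eq:duh}, the linearisation of the self-consistent operator at the equilibrium is $\Phi\mapsto GK*\Phi$.

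\subsection{Stability condition and damping results}\label{sec:results}

By Lemma \ref{lem:lin} below, $\hat K(\lambda)u=\int_0^\infty e^{-\lambda\tau}K(\tau)u\,d\tau$ converges for smooth $u$ and $\operatorname{Re}\lambda\ge0$. We call $\mu$ \emph{Penrose stable} if, for every such $\lambda$, the equation $u=G\hat K(\lambda)u$ has no nonzero solution in $C^\infty(M,\mathbb C)$.

\begin{theorem}\label{thm:main}
Let $\mu$ be Penrose stable. There are $\eps_0,C>0$ such that the following hold for $\eps\le\eps_0$.
\begin{enumerate}
\item The system \eqref{eq:VP} has a unique global classical solution with $f\in C([0,\infty);L^1)$ and $\Phi\in C([0,\infty);C^2)$.
\item $\|\Phi(t)\|_6\le C\eps\jb t^{-d}$ for all $t\ge0$.
\item There is a function $f_\infty(|v|)$ such that $f(t)\to f_\infty$ weak-$*$ in $L^\infty(TM)$ as $t\to\infty$.
\end{enumerate}
\end{theorem}
\begin{proof}See Section \ref{sec:newton}.\end{proof}

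\begin{theorem}\label{thm:monotone}
In the repulsive case, every $\mu$ that is nonincreasing in $|v|$ is Penrose stable. In particular, Theorem \ref{thm:main} applies to Maxwellians of any density and temperature.
\end{theorem}
\begin{proof}See Section \ref{sec:monotone}.\end{proof}

\begin{theorem}\label{thm:sharp}
Let $d=3$, let $M$ have constant curvature $-1$, and let $\mu$ be Penrose stable. There are smooth perturbations with $\eps$ arbitrarily small for which $\limsup_{t\to\infty}t^3\|\nabla\Phi(t)\|_0>0$.
\end{theorem}
\begin{proof}See Section \ref{sec:sharp}.\end{proof}

\begin{remark}
The proof of Theorem \ref{thm:main} uses only that $G1=0$, that $G:C^\alpha\to C^{\alpha+2}$ is bounded for noninteger $\alpha>0$, and that $\nabla G$ is bounded on $L^1$. It therefore also covers the smooth kernels of \cite{CHR}. The equilibrium $\mu=0$ is always stable. We do not treat surfaces, or Anosov manifolds whose curvature is not negative.
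\end{remark}

\subsection{The ball of potentials}

Fix an irrational $\beta\in(0,10^{-3})$ and set
\[
\nu=5-\beta,\quad k=d+7,\quad m=\nu+\tfrac{20}{21}(d-2),\quad N(t)=\jb t^{21/20},\quad w_\alpha(t)=\jb t^{-d}N(t)^{(\alpha-\nu)_+}.
\]
Thus $m$ is irrational and $5<m<k-4$. Let $B_\delta$ be the set of potentials, piecewise continuous in time with values in $C^2(M)$, such that
\[
\|\Phi\|_B:=\sup_{t\ge0}\ \max_{\alpha\in\{\nu,\,k+1/2\}}\frac{\|\Phi(t)\|_{\alpha+2}}{w_\alpha(t)}\le\delta .
\]
We write $\Phi_{\le s}=\Phi\,1_{[0,s]}$. Throughout, $\delta$ is small and $\eps\le\delta$. Implicit constants depend only on $M$, $\mu$, $a$ and the indices of the norms, and the positive constants $c,\sigma$ may decrease from line to line.

For $\Phi\in B_\delta$, interpolation gives $\|\Phi(t)\|_{\alpha+2}\lesssim\delta w_\alpha(t)$ for $0\le\alpha\le k+\frac12$. Hence
\begin{equation}\label{eq:moments}
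\int_0^t\jb s\|\Phi(s)\|_{\alpha+2}\,ds\lesssim\delta N(t)^{(\alpha-m)_+},\qquad \alpha=0,\tfrac12,1,\dots,k+\tfrac12 .
\end{equation}
The speed of a particle changes by $O(\delta)$ in total, so \eqref{eq:duh} gives
\begin{equation}\label{eq:sup}
|h(t,x,v)|\lesssim\delta e^{-c|v|^2}.
\end{equation}
For $u$ on $M$ let $u^\circ$ be $u$ minus its mean, and let $\|u\|_{-2}=\sup\{\int uu':\|u'\|_2\le1\}$. For $\psi$ on $TM$ let $\bar\psi(r)$ be its average over $\{|v|=r\}\subset TM$.

\section{Proof of uniform regularity and mixing for a prescribed potential}\label{sec:apriori}

\subsection{Two-point coordinates}

Fix $t\ge1$ and points $y_0,x_0$ of the universal cover $\tilde M$, and put $r=\operatorname{dist}(x_0,y_0)/t$. Take Fermi coordinates $z=(z_1,z_\perp)$ along a geodesic line through the two points, so that $y_0=0$ and $x_0=rte$, where $e=(1,0)$. On $|z_\perp|\le1$ the metric $g$, its inverse and all their derivatives are uniformly bounded. The Christoffel symbols satisfy
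\[
\Gamma(z_1,0)=0,\qquad (\partial_\xi\Gamma)(z_1,0)(e,e)=\sR(z_1)\xi,
\]
where the curvature matrix $\sR$ is symmetric, $\sR e=0$, and $\sR\le-\lambda_0^2$ on $e^\perp$.

Write a path as $z(s)=rse+\zeta(s)$, $0\le s\le t$, and let $b=(\zeta(0),\zeta(t))$ be the coordinates of its endpoints $(y,x)$. Define
\[
\omega(s)=\frac1{1+r}+\min(s,t-s),\qquad \omega_*(s)=\frac1{1+r}+s,
\]
and let $W$ be the Banach space with norm
\[
\|\zeta\|_W=|\zeta(0)|+|\zeta(t)|+\int_0^t\omega\,(|\ddot\zeta|+r^2|\zeta_\perp|)\,ds .
\]
The space $W_*$ is defined in the same way, with weight $\omega_*$ and the condition $\zeta(t)=0$. Their elementary properties are in Lemma \ref{lem:aux}. We write $L^1_\omega=L^1(\omega\,ds)$.

Put $\Phi^{[i]}(s)=(\partial_z^i\Phi)(s,z(s))$ and
\[
p=(b,\Phi^{[1]},\Phi^{[2]})\in\R^{2d}\times L^1_\omega\times L^1_\omega .
\]
We call a quantity attached to a trajectory \emph{regular} if it is a smooth, possibly Banach space valued, function of $p$ on a ball about $0$, where the radius of the ball and the bounds on the function and on each of its derivatives are independent of $t,x_0,y_0$. By shrinking the ball, a regular quantity can be kept as close as we wish to its value at $p=0$.

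\begin{lemma}\label{lem:two}
There is $c_0>0$ such that the following hold when $|b|\le c_0$ and $\int_0^t(1+\min(s,t-s))\|\Phi(s)\|_2\,ds\le c_0$.
\begin{enumerate}
\item Exactly one trajectory in $\tilde M$ has the endpoints $b$. Both $\zeta$ and $D_b\zeta$ are regular in $W$, and $\zeta=0$ at $p=0$. The derivative of $\zeta$ when $\Phi$ is varied in a direction $\Psi$ is a regular linear map applied to $\Psi^{[1]}$. For fixed $x$, the map from the final velocity $v$ to $y$ is a diffeomorphism $T_xM\to\tilde M$.
\item $\partial_{y_1}\zeta$ is regular in $W_*$, and equals $(1-s/t)e$ at $p=0$. If $x=x_0$, then $\|\zeta\|_{W_*}\lesssim|b|+\int_0^t\jb s\|\Phi(s)\|_1ds$.
\item Let $J=|\det\partial v/\partial y|$ and let $J_0$ be its value at $p=0$. Then $\log(J/J_0)$ is regular.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1: the trajectory.} The equation of motion is
\begin{equation}\label{eq:motion}
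\ddot\zeta+\Gamma(z)(\dot z,\dot z)+g^{-1}(z)\Phi^{[1]}=0 .
\end{equation}
The middle term is a sum of functions of $z$ with bounded derivatives, multiplied by $r^2\zeta_\perp$, $r\zeta_\perp\dot\zeta$ or $\dot\zeta\dot\zeta$. By \eqref{eq:W} it is a uniformly smooth map from a ball of $W$ to $L^1_\omega$. Regard $\Phi^{[1]}$ as an independent variable. The linearisation in $\zeta$ at the origin is the operator $L^0$ of Lemma \ref{lem:aux}, so the implicit function theorem gives $\zeta$ as a regular function of $(b,\Phi^{[1]})$. The map $\zeta\mapsto\partial\Phi(\cdot,z(\cdot))$ has size and Lipschitz constant $O(c_0)$. The contraction principle therefore gives an actual trajectory.

Let $\mathsf d(s)$ be the distance between two trajectories with the same endpoints. Distance is convex on $\tilde M\times\tilde M$, so $\ddot{\mathsf d}\ge-\|\nabla^2\Phi\|_0\mathsf d$ where $\mathsf d>0$. Hence $\max\mathsf d\lesssim c_0\max\mathsf d$, and $\mathsf d=0$. As $x_0,y_0$ were arbitrary, $v\mapsto y$ is a bijection.

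\textbf{Step 2: the linearised equation.} Let $U(z_1)$ be a bounded symmetric solution of $U'+U^2+\sR=0$ with $Ue=0$ (Appendix \ref{app:lit}). All its derivatives are bounded, by the equation. Put $S=\dot z_1U(z_1)$, so that $\dot S+S^2=\ddot\zeta_1U-\dot z_1^2\sR$. The linearisation of \eqref{eq:motion} along the trajectory is the case $\vartheta=1$ of
\[
L_\vartheta\xi=\ddot\xi-(\dot S+S^2)\xi+\vartheta(P\dot\xi+E\xi),\qquad0\le\vartheta\le1,
\]
where $P=2\Gamma(z)(\dot z,\cdot)$ and
\[
E\xi=\big[(\partial_\xi\Gamma)(z)(\dot z,\dot z)-\dot z_1^2\sR(z_1)\xi\big]+\ddot\zeta_1U\xi+(\partial_\xi g^{-1})\Phi^{[1]}+g^{-1}\Phi^{[2]}\xi .
\]
Every term in the square bracket contains $\dot z_1^2\zeta_\perp$ or $\dot z\,\dot\zeta_\perp$. By \eqref{eq:W}, $P\in L^1(ds)$ and $E\in L^1_\omega$ are regular and vanish at $p=0$. By \eqref{eq:W} and \eqref{eq:Wstar}, $L_\vartheta$ is regular as an operator $W\to L^1_\omega$ and as an operator $W_*\to L^1_{\omega_*}$. It equals $L^0$ at $p=0$. Hence the solution operators of both Dirichlet problems are regular.

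A derivative $\xi$ of $\zeta$ in $b$ solves $L_1\xi=0$, and the derivative in a direction $\Psi$ solves $L_1\xi=-g^{-1}\Psi^{[1]}$. Unique solvability of the Dirichlet problem also shows that $\partial y/\partial v$ is invertible. This proves item 1 and the first claim of item 2. The second claim follows by integrating along the path $(\theta b,\theta\Phi)$, $0\le\theta\le1$.

\textbf{Step 3: the Jacobian.} We use a computation of Gelfand--Yaglom type \cite{GY}. Let $Y_\vartheta$ be the matrix solution of $L_\vartheta Y=0$ with $Y(t)=0$ and $\dot Y(t)=I$. Up to the volume densities at the endpoints, $J=|\det Y_1(0)|^{-1}$.

Let $\mathsf Y(z_1)$ be an invertible solution of $\mathsf Y'=U\mathsf Y$, and $H=(\mathsf Y^{T}\mathsf Y)^{-1}$. Since $S$ is symmetric, differentiating twice shows that
\[
Y_0(s)=-\mathsf Y(z_1(s))\Big(\int_s^tH(z_1(s'))\,ds'\Big)\mathsf Y(z_1(t))^{T}.
\]
We have $(\log|\det\mathsf Y|)'=\operatorname{tr}U$. Also $\mathsf YH^{(j)}\mathsf Y^T$ is bounded for each $j$, so $-C_jH\le H^{(j)}\le C_jH$ as quadratic forms. Thus all derivatives of positive order of $\log|\det Y_0(0)|$ with respect to $\zeta\in W$ are uniformly bounded.

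Let $\mathbb G$ be the Dirichlet Green operator of $L_\vartheta$ and write $Y=Y_\vartheta$. For $s>s'$ its kernel has the form $Y(s)C(s')$. Differentiating the equation in $\vartheta$ gives
\[
\partial_\vartheta Y=-\mathbb G(P\dot Y+EY)+Y\,Y(0)^{-1}\partial_\vartheta Y(0).
\]
The $s$-derivative of the left side vanishes at $s=t$. So $Y(0)^{-1}\partial_\vartheta Y(0)=\int_0^tC(P\dot Y+EY)\,ds$, and
\begin{equation}\label{eq:trace}
\partial_\vartheta\log|\det Y(0)|=\int_0^t\operatorname{tr}\big(P(s)\,\partial_1\mathbb G(s+,s)+E(s)\,\mathbb G(s,s)\big)\,ds .
\end{equation}
Since $\mathbb G:L^1_\omega\to W$ is bounded, \eqref{eq:W} gives $|\mathbb G(s,s')|+\omega(s)|\partial_1\mathbb G(s,s')|\lesssim\omega(s')$. These kernels are continuous on $s\ge s'$, so the bound holds on the diagonal. The same applies to each $p$-derivative of $\mathbb G$. Hence \eqref{eq:trace} is regular, and integration in $\vartheta$ proves item 3.
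\end{proof}

Choose a maximal $c_0/8$-separated set $(y_i)$ in $\tilde M$, and a partition of unity $(\pi_i)$ with uniformly bounded derivatives subordinate to the balls $B(y_i,c_0/4)$. Let $r_i,J_{0,i}$ correspond to the pair $(y_i,x_0)$. For $x$ near $x_0$ and any function $\A$ of the trajectory,
\begin{equation}\label{eq:patch}
\int_{T_xM}\A\,dv=\sum_i\int\pi_i\,\A\,J\,dy,\qquad
\sum_iJ_{0,i}\,q(r_i)\lesssim\int_{\R^d}\sup_{|r-|v||\le1/t}q(r)\,dv\quad(q\ge0).
\end{equation}
The inequality follows from the identity with $\Phi=0$, since then $|v|=\operatorname{dist}(x,y)/t$ and $J\asymp J_{0,i}$ on the $i$th ball. We estimate H\"older norms in $x$ by treating each patch in its own Fermi coordinates.

Two kinds of integrand will occur. By \eqref{eq:W}, $|\dot\zeta|\lesssim(1+r)\|\zeta\|_W$. Hence, by \eqref{eq:duh}, the value of $h(s_0)$ on the trajectory, for any $s_0\le t$, has the form
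\begin{equation}\label{eq:amp}
e^{-cr^2}\big(\eps\A_0+\A_1[\Phi^{[1]}1_{[0,s_0]}]\big),
\end{equation}
where $\A_0$ is regular and $\A_1$ is a regular linear form. (For $\A_0$ only $k+2$ derivatives are available, and no more are used.)

Next, fix a smooth $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\chi_{\le R}(v)=\chi(|v|/R)$ and $\chi_R=\chi_{\le R}-\chi_{\le R/2}$. If $1\le\tau\le t/2$, then $|\dot\zeta(t-\tau)|\lesssim\|\zeta\|_W/\tau$. So for $R\ge1/\tau$,
\begin{equation}\label{eq:cut}
\text{$\chi_{\le R}$ and $\chi_R$, evaluated at time $t-\tau$, are regular and vanish unless $r\lesssim R$.}
\end{equation}

Below, $D$ denotes a derivative in $b$, and $N=N(t)$.

\begin{lemma}\label{lem:chain}
Let $\Phi\in B_\delta$ and let $\A$ be regular.
\begin{enumerate}
\item For $j\le k$, $D^j\A$ is a finite sum of terms
\[
\A_*\big[\Phi^{[2+i_1]},\dots,\Phi^{[2+i_n]}\big],\qquad n\ge0,\quad i_1,\dots,i_n\ge1,\quad i_1+\dots+i_n\le j,
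\]
where $\A_*$ is a regular $n$-linear form on $L^1_\omega$. In particular $|D^j\A|\lesssim1$ for $j\le5$.
\item Suppose that $\Phi\in B_\delta$ depends affinely on parameters $\theta,\theta'$, and that $\partial_\theta\Phi$ and $\partial_{\theta'}\Phi$ lie in $B_\delta$ and vanish outside $[t-\tau,t]$, where $1\le\tau\le t/2$. With $\kappa=\delta\tau^2t^{-d}$ and $j\le5$,
\[
|D^j\partial_\theta\A|\lesssim\kappa\,t^{0.06},\qquad|D^j\partial_\theta\partial_{\theta'}\A|\lesssim\kappa^2t^{2.11}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Item 1 follows by induction from $D\Phi^{[i]}=\Phi^{[i+1]}D\zeta$, the regularity of $D\zeta$, and \eqref{eq:moments}.

For item 2, write $\Psi$ for either parameter derivative of $\Phi$. Then $\partial_\theta(\Phi^{[i]})=\Psi^{[i]}+\Phi^{[i+1]}\partial_\theta\zeta$, and $\partial_\theta\zeta$ is linear in $\Psi^{[1]}$. After $l$ parameter derivatives each term therefore has $l$ further factors $\Psi^{[2+i]}$ with $i\ge-1$, and the positive indices of all its factors sum to at most $j+l$. Such a factor has norm $O(\kappa N^{(i-\nu)_+})$ in $L^1_\omega$. For $l=2$ we obtain $\kappa^2N^{7-\nu}\lesssim\kappa^2t^{2.11}$. For $l=1$ the index of the $\Psi$ factor is at most $5$. The exponent of $N$ is then at most $\max(\beta,6-m)\le\frac1{21}+\beta$.
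\end{proof}

\subsection{Smoothing with a positive kernel}

Derivatives of $h(s_0)$ may be exponentially large in $s_0$, so exponential mixing cannot be applied to it directly. The next lemma is uniform in $s_0$. Let $\|\psi\|_{(R)}$ be the $C^1$ norm of $(x,v)\mapsto\psi(x,Rv)$ on $\frac12\le|v|\le2$.

\begin{lemma}\label{lem:mix}
Let $\Phi\in B_\delta$, $s_0\ge0$, $\tau\ge1$ and $R>0$. If $\psi\in C^1(TM)$ is supported in $R/2\le|v|\le2R$ and $\bar\psi=0$, then
\[
\Big|\int h(s_0)\,\psi\circ\varphi_\tau\Big|\lesssim\delta R^de^{-\sigma R\tau}\|\psi\|_{(R)} .
\]
\end{lemma}

\begin{proof}
Put $\ell=R\tau$ and normalise $\|\psi\|_{(R)}=1$. By \eqref{eq:sup} we may assume $\ell\ge2$.

There are $\Psi_1,\dots,\Psi_n\in C_c^\infty((0,1)\times M)$ with the following property. If $Z^q$ is the time-one map for the potential $\sum q_j\Psi_j$, then $q\mapsto Z^q(x,v)$ is a submersion at $q=0$ whenever $\frac14\le|v|\le4$. Indeed, suppose a covector annihilates the variations produced by all potentials. The symplectic form identifies it with a Jacobi field $Y$ along the geodesic $X$ such that $\int_0^1\nabla\Psi(s,X(s))\cdot Y(s)\,ds=0$ for every $\Psi$. Hence $Y=0$, and by compactness finitely many $\Psi$ suffice.

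Consider the kicked potential
\[
\Phi^q(s,x)=\Phi_{\le s_0}(s,x)+R^2\sum_jq_j\Psi_j\big(R(s-s_0),x\big),
\]
and let $I(q)=\int h(s_0)\,\psi\circ Z_{s_0,s_0+\tau}$, computed with its flow. We have to bound $I(0)$.

Use two-point coordinates with horizon $t=s_0+2\tau$. The kick contributes $O(\ell|q|)$ to $\int(1+\min(s,t-s))\|\Phi^q\|_3\,ds$. So Lemma \ref{lem:two} applies for $|q|\le c/\ell$, and $|\partial_qp|\lesssim\ell$ at fixed endpoints. By Liouville's theorem, $I(q)$ is the integral over $x\in M$ of \eqref{eq:patch}, with $\A$ the product of \eqref{eq:amp} and the value of $\psi$ at time $t-\tau$. The first factor is $O(\delta)$ and its $q$-derivative is $O(\delta\ell)$. As in \eqref{eq:cut}, the second factor is uniformly Lipschitz in $p$ and vanishes unless $r\lesssim R$. Therefore
\begin{equation}\label{eq:lipq}
|I(q)-I(0)|\lesssim\delta R^d\ell\,|q| .
\end{equation}

Let $\eta_\gamma$ be a smooth probability density on the unit ball of $\R^n$, rescaled to the ball of radius $\gamma\le c/\ell$. In the variable $v/R$ the flow during the kick is $Z^q$, and
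\[
\int\eta_\gamma I\,dq=\int\tilde h\ \psi\circ\varphi_{\tau-1/R},\qquad\tilde h=\int\eta_\gamma(q)\,h(s_0)\circ(Z^q)^{-1}dq .
\]
For small $q$ the map $q\mapsto(Z^q)^{-1}(x,v)$ is also a submersion. A derivative of $h(s_0)\circ(Z^q)^{-1}$ in the rescaled phase space is thus a combination of its $q$-derivatives, with fixed smooth coefficients. Integrating by parts in $q$ and using \eqref{eq:sup}, we get $\|\tilde h\|_{(R)}\lesssim\delta/\gamma$. Now \eqref{eq:liv}, applied on each sphere bundle, gives
\[
\Big|\int\eta_\gamma I\,dq\Big|\lesssim\delta R^d\gamma^{-1}e^{-\sigma_0\ell/2}.
\]
Combine this with \eqref{eq:lipq} and take $\gamma=ce^{-\sigma_0\ell/4}$.
\end{proof}

Define $\rho_{\le R}[\Phi]=\int\chi_{\le R}\,h(t)\,dv$ and $\rho_R[\Phi]=\int\chi_R\,h(t)\,dv$.

\begin{lemma}\label{lem:shell}
Let $1\le\tau\le t/2$ and $R\ge1/\tau$, and let $\Phi\in B_\delta$ vanish after time $t-\tau$. Then
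\[
\|\rho_{\le R}[\Phi]\|_5+\|\rho_R[\Phi]\|_5\lesssim\delta R^d,\qquad\|\rho_R[\Phi]^\circ\|_\nu\lesssim\delta R^de^{-\sigma R\tau}.
\]
\end{lemma}

\begin{proof}
Speed is constant on $[t-\tau,t]$. The first bound therefore follows from \eqref{eq:patch}--\eqref{eq:cut}, Lemma \ref{lem:chain} and \eqref{eq:moments}. Lemma \ref{lem:mix} with $\psi=\chi_Ru^\circ$, $\|u\|_2\le1$, gives the second bound in the norm $\|\cdot\|_{-2}$. Interpolate by \eqref{eq:interp}.
\end{proof}

\subsection{The response of radial states}

For $\psi$ on the unit sphere bundle $SM$, let $\sM_\ell\psi(x)=\int_{S_xM}\psi\circ\varphi_{-\ell}$.

\begin{lemma}\label{lem:lin}
Let $\alpha\ge1$. If $\psi$ has zero mean, then $\|\sM_\ell\psi\|_\alpha\lesssim e^{-\sigma\ell}\|\psi\|_{\alpha+\beta}$. Moreover, with $[F]_\tau=\int_0^\infty|F(r)|e^{-\sigma r\tau}r^{d-1}dr$, the following hold for radial $F$ with Gaussian decay:
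\begin{align}
\|K_F(\tau)u\|_\alpha&\lesssim[F']_\tau\,\|u\|_{\alpha+1+\beta},\label{eq:K1}\\
\|K_F(\tau)u\|_\alpha&\lesssim\tau[F]_\tau\,\|u\|_{\alpha+2+\beta},\label{eq:K2}\\
\|K_F(\tau)u\|_\alpha&\lesssim\tau^2[F_1]_\tau\,\|u\|_{\alpha+3+\beta}\quad\text{if }F=r^{1-d}(r^{d-1}F_1)',\ |F_1|\lesssim e^{-cr^2}.\label{eq:K3}
\end{align}
In particular,
\begin{equation}\label{eq:free}
\|K(\tau)u\|_\alpha\lesssim\jb\tau^{-d-1}\|u\|_{\alpha+1+\beta},\qquad\|\rho[0](t)^\circ\|_{k+1/2}\lesssim\eps\jb t^{-d}.
\end{equation}
\end{lemma}

\begin{proof}
We first show that $\sM_\ell$ is bounded in each H\"older norm, uniformly in $\ell$. This is clear for $\ell\le2$. For $\ell\ge2$ use \eqref{eq:patch} with $\Phi=0$ and $t=\ell$. Then $\sM_\ell\psi(x)$ is the integral of $\ell J\,\psi(z(0),\dot z(0))$ against the Dirac measure of $\operatorname{dist}(x,y)-\ell$. Only patches with $|r_i-1|\le1/\ell$ occur. On them the gradient of the distance, which is given by the unit velocities at the endpoints, is regular, and $\partial_{y_1}\operatorname{dist}$ is close to $-1$. Solving for $y_1$ shows that a patch contributes $O(\ell J_{0,i}\|\psi\|_\alpha)$ in $C^\alpha$. By \eqref{eq:patch} the sum is $O(\|\psi\|_\alpha)$. The first assertion now follows from \eqref{eq:liv} and \eqref{eq:interp}.

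Put $\mathsf m(\ell)u=\sM_\ell\X u$ and $\mathsf n(\ell)=\mathsf m'(\ell)+(d-1)\mathsf m(\ell)/\ell$. Polar coordinates and integration by parts give
\[
K_F(\tau)=\int F'\,\mathsf m(r\tau)\,r^{d-1}dr=-\tau\int F\,\mathsf n(r\tau)\,r^{d-1}dr=\tau^2\int F_1\,\mathsf n'(r\tau)\,r^{d-1}dr .
\]
We have $\mathsf m(0)=0$ and $\mathsf m^{(j)}(\ell)u=(-1)^j\sM_\ell\X^{j+1}u$, and $\X^{j+1}u$ has zero mean. This proves \eqref{eq:K1}--\eqref{eq:K3}. For \eqref{eq:free}, use $|\mu'(r)|\lesssim re^{-cr^2}$ and $\rho[0](t)^\circ=\int\sM_{rt}\big(h_0(\cdot,r\,\cdot)-\bar h_0(r)\big)r^{d-1}dr$.
\end{proof}

The average $\bar h$ does not tend to zero. Its response must therefore be estimated using only the two derivatives that $G$ provides.

\begin{lemma}\label{lem:avg}
For $\Phi\in B_\delta$, $s_1\ge0$ and $F=\bar h(s_1)$,
\[
\|K_F(\tau)u\|_\nu\lesssim\delta^{1/2}\jb\tau^{3/2-d}\|u\|_{\nu+2}.
\]
\end{lemma}

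\begin{proof}
Averaging the transport equation gives
\begin{equation}\label{eq:flux}
\partial_s\bar h=r^{1-d}\partial_r(r^{d-1}\mathsf j),\qquad\mathsf j=\overline{f\,\nabla\Phi\cdot v/|v|},\qquad|\mathsf j|\lesssim\jb s^{-d}e^{-cr^2}.
\end{equation}
Replace $\Phi$ by $\Phi_{\le s_1}$ and let $T\ge1$. Then $F-\bar h(T)$ is as in \eqref{eq:K3}, with $|F_1|\lesssim T^{-2}e^{-cr^2}$. We claim that
\begin{equation}\label{eq:lipavg}
|\partial_r\bar h(T,r)|\lesssim Te^{-cr^2}\qquad\text{for }r>2/T .
\end{equation}
Let $\phi\in C_c^1((2/T,\infty))$, and apply \eqref{eq:patch} to $\int h(T)\phi'(|v|)\,dv$ with $t=T$ and $x_0=x$. By item 2 of Lemma \ref{lem:two} and \eqref{eq:Wstar}, $T(v-r_ie)$ is small, and $T\partial_{y_1}v$ is regular and close to $-e$. On the patches that contribute, $r_iT\ge1$. So $T\partial_{y_1}|v|$ is close to $-1$ and $T\partial_{y_1}^2|v|$ is bounded. Integration by parts in $y_1$ yields
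\[
\Big|\int h(T)\,\phi'(|v|)\,dv\Big|\lesssim T\int|\phi(|v|)|\,e^{-c|v|^2}dv .
\]
Integrating in $x$ and using \eqref{eq:sup} proves \eqref{eq:lipavg}.

Normalise $\|u\|_{\nu+2}=1$ and decompose $u=\sum u_n$ as in Appendix \ref{app:lit}. Write
\[
F=(1-\chi_{\le2/T})\bar h(T)+\chi_{\le2/T}\,\bar h(T)+\big(F-\bar h(T)\big),
\]
and apply \eqref{eq:K1}, \eqref{eq:K2} and \eqref{eq:K3} to the three terms in turn. With $T=n^{2/3}$,
\[
\|K_F(\tau)u_n\|_\nu\lesssim n^\beta\jb\tau^{2-d}\big(Tn^{-1}+T^{-1}+nT^{-2}\big)\lesssim n^{\beta-1/3}\jb\tau^{2-d}.
\]
On the other hand, \eqref{eq:K2} and \eqref{eq:sup} give the bound $\delta n^\beta\jb\tau^{1-d}$. Take the geometric mean and sum over dyadic $n$.
\end{proof}

\section{Construction of the fixed point by Newton's method}\label{sec:newton}

Define the remainder $\cR[\Phi]=\rho[\Phi]-\rho[0]-K*\Phi$. The Newton map for the equation $\Phi=G\rho[\Phi]$, with the derivative frozen at the equilibrium, is
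\begin{equation}\label{eq:newton}
\cN\Phi=\Phi-(I-GK*)^{-1}(\Phi-G\rho[\Phi])=(I-GK*)^{-1}G\big(\rho[0]+\cR[\Phi]\big).
\end{equation}
We need two properties, which are proved in \S\ref{sec:frechet} and \S\ref{sec:res}.

\begin{proposition}\label{prop:frechet}
For every $\eta>0$ there is $\delta_0>0$ such that, for $\eps\le\delta\le\delta_0$ and $\Phi\in B_\delta$,
\[
\|\cR[\Phi](t)\|_\alpha\le\eta\,\delta\,w_\alpha(t),\qquad t\ge0,\quad\alpha\in\{\nu,k+\tfrac12\}.
\]
\end{proposition}

\begin{proposition}\label{prop:res}
If $\mu$ is Penrose stable, then $(I-GK*)^{-1}$ is causal and bounded on $C_b([0,\infty);C^{\nu+2})$. It is also bounded for $\|\cdot\|_B$ on potentials that are continuous in time.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $B_\delta'$ consist of the continuous elements of $B_\delta$. It is a closed convex subset of $C([0,\infty);C^2)$ with the topology of locally uniform convergence. By \eqref{eq:free} and the two propositions, $\|\cN\Phi\|_B\le C_1(\eps+\eta\delta)$ on $B_\delta'$, for some $C_1\ge1$. Take $\eta=1/(2C_1)$ and $\delta=2C_1\eps$. For small $\eps$, $\cN$ then maps $B_\delta'$ into itself.

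If $\Phi_n\to\Phi$ in $B_\delta'$, the flows converge, so $\rho[\Phi_n]\to\rho[\Phi]$ locally uniformly. Interpolation with the high norm upgrades the convergence of the potentials to $C^{\nu+2}$ and that of the densities to $C^\nu$. So $\cN$ is continuous. Next, $\cN\Phi=G\rho[\Phi]+GK*(\cN\Phi-\Phi)$. The second term is equicontinuous in time, because $GK$ is an integrable kernel on $C^{\nu+2}$. So is the first, by $\partial_t\rho[\Phi]=-\operatorname{div}\int vh\,dv$, \eqref{eq:sup} and \eqref{eq:interp}. By the Arzel\`a--Ascoli theorem, $\cN B_\delta'$ is relatively compact. The Schauder--Tychonoff theorem gives a fixed point. This proves existence and item 2.

Let $(\tilde f,\tilde\Phi)$ be another solution. Then $f-\tilde f$ is transported by the flow of $\tilde\Phi$ with source $\nabla(\Phi-\tilde\Phi)\cdot\nabla_vf$. On bounded time intervals $\sup_x\int|\nabla_vf|\,dv$ is bounded, by the flow estimate in Lemma \ref{lem:short}. Since $\nabla G$ is bounded on $L^1$, Gronwall's inequality for $\|f-\tilde f\|_{L^1}$ gives uniqueness.

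By \eqref{eq:sup} and \eqref{eq:flux}, $\bar f(t)$ has a weak-$*$ limit $f_\infty$. Let $\psi$ be as in Lemma \ref{lem:mix}. For fixed $\tau$, the decay of $\Phi$ gives
\[
\int f(t)\psi=\int h(t-\tau)\,\psi\circ\varphi_\tau+o(1)\qquad(t\to\infty).
\]
Applying Lemma \ref{lem:mix} and letting $\tau\to\infty$, we get $\int f(t)\psi\to0$. Such $\psi$ and the radial functions span a dense subspace of $L^1(TM)$, which proves item 3.
\end{proof}

\subsection{Fr\'echet differentiability}\label{sec:frechet}

Proposition \ref{prop:frechet} follows from the next three lemmas, by choosing first $T$ large and then $\delta$ small. In all three, $\Phi\in B_\delta$.

\begin{lemma}\label{lem:short}
For $t\le T$ we have $\|\cR[\Phi](t)\|_{k+1/2}\le C_T\delta^2$.
\end{lemma}

\begin{proof}
The remainder is the $v$-integral of the difference between \eqref{eq:duh} and the same expression with $Z_{t,s}$ replaced by $\varphi_{s-t}$. On a region $\jb{|v|}\asymp R$, rescale velocities by $R$. The spray then has derivatives of size $O(R)$, and the force is $O(\delta)$ in $C^{k+3/2}$. By Gronwall's inequality, both flows are bounded by $C_Te^{C_TR}$ in $C^{k+1/2}$, and they differ there by at most $C_T\delta e^{C_TR}$. The functions $h_0$ and $\nabla\Phi\cdot\nabla_v\mu$ are bounded by $C_T\delta e^{-cR^2}$ in $C^{k+3/2}$. The Gaussian factor absorbs $e^{C_TR}$, and the lemma follows.
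\end{proof}

\begin{lemma}\label{lem:low}
For large $t$ we have $\|\cR[\Phi](t)\|_\nu\lesssim\delta(\delta^c+t^{-c})\,t^{-d}$.
\end{lemma}

\begin{proof}
Put $\tau_0=t^{1/5}$ and $\tau_1=t^{1/10}$. At time $t$, write $\rho[\Phi]-\rho[0]=(I)+(II)+(III)$, where
\[
(I)=\rho[\Phi_{\le t/2}]-\rho[0],\quad(II)=\rho[\Phi_{\le t-\tau_1}]-\rho[\Phi_{\le t/2}],\quad(III)=\rho[\Phi]-\rho[\Phi_{\le t-\tau_1}].
\]
Each term has zero mean by conservation of mass, so constants may be discarded.

\textbf{Step 1: early times.} Split $(I)$ using $\chi_{\le R}$ with $R=2/t$ and $\chi_R$ with $R=4/t,8/t,\dots$, and call the pieces $u_R$. By Lemma \ref{lem:shell},
\[
\|u_R\|_5\lesssim\delta R^d,\qquad\|u_R^\circ\|_{-2}\lesssim\delta R^de^{-\sigma Rt}.
\]
We also have $\|u_R\|_0\lesssim\delta(\delta+R)R^d$. Indeed, the second term of \eqref{eq:duh} is the change of $\mu$ along the trajectory, which is $O(\delta(\delta+R))$ because $|\mu'(r)|\lesssim r$. For the first term use the potentials $\theta\Phi_{\le t/2}$ in \eqref{eq:patch}. Since $|\partial_\theta p|\lesssim\delta$, its contribution changes by $O(\eps\delta R^d)$ as $\theta$ goes from $0$ to $1$.

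Taking the geometric mean of the two weak bounds and using \eqref{eq:interp} gives $\|u_R^\circ\|_\nu\lesssim\delta R^d(\delta+R)^ce^{-\sigma Rt}$. Summing over $R$,
\[
\|(I)\|_\nu\lesssim\delta(\delta+1/t)^c\,t^{-d}.
\]

\textbf{Step 2: intermediate times.} Write $(II)$ as a dyadic sum of differences $\rho[\Phi_{\le t-\tau}]-\rho[\Phi_{\le t-\tau'}]$, with $\tau_1\le\tau<\tau'\le\min(2\tau,t/2)$. Let $R=(\log t)^2/\tau$. By Lemma \ref{lem:shell}, the shells $\chi_{2R},\chi_{4R},\dots$ contribute $O(\delta e^{-\sigma\log^2t})$ modulo constants. For the part with $\chi_{\le R}$, join the two potentials by a segment. By \eqref{eq:patch}--\eqref{eq:cut} and item 2 of Lemma \ref{lem:chain}, the difference is $O(R^d\delta\tau^2t^{-d+0.06})$ in $C^5$. Since $d\ge3$, summation gives
\[
\|(II)\|_\nu\lesssim\delta\,\tau_1^{2-d}\,t^{-d+0.06}(\log t)^{2d}\lesssim\delta t^{-d-0.03}.
\]

\textbf{Step 3: recent times.} Put $s_1=t-\tau_0$. Let $\Phi_1,\Phi_2,\Phi_3$ be the restrictions of $\Phi$ to $[0,s_1]$, $(s_1,t-\tau_1]$ and $(t-\tau_1,t]$. By Lemma \ref{lem:chain}, all second parameter derivatives of $\rho[\Phi_1+\theta'\Phi_2+\theta\Phi_3](t)$ are bounded in $C^5$ by a constant times $\delta^2\tau_0^4t^{-2d+2.11}\le\delta^2t^{-d-0.09}$. Up to this error, $(III)$ is the $\theta$-derivative at $\theta=\theta'=0$. This derivative is $\Lambda[f(s_1)]$, where
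\[
\Lambda[\psi]=\int_{t-\tau_1}^t\int_{T_xM}\big(\nabla\Phi(s)\cdot\nabla_v(\psi\circ\varphi_{s_1-s})\big)\circ\varphi_{s-t}\,dv\,ds .
\]
For the rest of the proof $h=h(s_1)$, and we split $f(s_1)=\mu+\bar h+(h-\bar h)$. For radial $F$ we have $\Lambda[F]=\int_{t-\tau_1}^tK_F(t-s)\Phi(s)\,ds$. Hence \eqref{eq:free} and Lemma \ref{lem:avg} give
\[
\|\Lambda[\mu]-K*\Phi(t)\|_\nu\lesssim\delta t^{-d-c},\qquad\|\Lambda[\bar h]\|_\nu\lesssim\delta^{3/2}t^{-d}.
\]

It remains to bound $\Lambda[h-\bar h]$. For $R\ge1/\tau_0$, and $\chi_\bullet$ equal to $\chi_{\le R}$ or $\chi_R$, we have
\begin{equation}\label{eq:strongLam}
\|\Lambda[\chi_\bullet h]\|_5+\|\Lambda[\chi_\bullet\bar h]\|_5\lesssim R^d\,\delta\,\tau_1^2\,t^{-d+0.06}.
\end{equation}
For the first term, note that $\Lambda[\chi_\bullet h]$ is the $\theta$-derivative at $0$ of $\int(\chi_\bullet h)\circ Z_{t,s_1}dv$ for the potential $\Phi_1+\theta\Phi_3$. So \eqref{eq:patch}--\eqref{eq:cut} and Lemma \ref{lem:chain} apply. For the second term use \eqref{eq:K2}. With $R_0=(\log t)^2/\tau_0$, the part with $\chi_{\le R_0}$ is thus $O(\delta t^{-d-c})$.

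Now let $R=2R_0,4R_0,\dots$ and $\|u\|_2\le1$. Put $\psi_s=\nabla\Phi(s)\cdot\nabla_v(u\circ\varphi_{t-s})$. Integration by parts in $v$ gives
\[
\int_Mu\,\Lambda[\chi_R(h-\bar h)]=-\int_{t-\tau_1}^t\int h\ \big(\chi_R(\psi_s-\bar\psi_s)\big)\circ\varphi_{s-s_1}\,ds .
\]
Here $\|\psi_s\|_{(R)}\lesssim R^{-1}e^{CR\tau_1}$ and $s-s_1\ge\tau_0/2$. As $\tau_1/\tau_0\to0$, Lemma \ref{lem:mix} bounds the right side by a constant times $\delta tR^de^{-\sigma R\tau_0}$ for large $t$. Interpolating with \eqref{eq:strongLam} and summing over $R$ gives $O(\delta te^{-\sigma\log^2t})$ in $C^\nu$. This completes the proof.
\end{proof}

In the high norm we do not use mixing. Derivatives transverse to a trajectory are damped by the curvature, and derivatives along it are integrated by parts.

\begin{lemma}\label{lem:high}
For $t\ge2$ we have $\|\cR[\Phi](t)\|_{k+1/2}\lesssim\delta(\delta+t^{-c})\,w_{k+1/2}(t)$.
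\end{lemma}

\begin{proof}
Write $w=w_{k+1/2}(t)=\jb t^{-2}N^{k+1/2-m}$ and $|\Phi|_\alpha=\sup_{s\le t}\|\Phi(s)\|_\alpha$. The weights $w_\alpha$ are increasing in time for $\alpha\ge k-\frac32$. Hence
\begin{equation}\label{eq:topnorms}
|\Phi|_{k+5/2-j}\lesssim\delta wN^{-j},\qquad0\le j\le2 .
\end{equation}
By \eqref{eq:sup}, \eqref{eq:free} and \eqref{eq:topnorms}, $\rho[0]$ and $K*\Phi$ satisfy the required bound. It remains to estimate the $k$th derivatives of $\rho[\Phi]$ in $C^{1/2}$.

By \eqref{eq:amp}, the integrand of \eqref{eq:patch} on one patch is $J_0e^{-cr^2}\A$, where $\A=\eps\A_0+\A_1[\Phi^{[1]}]$, and $\A_0,\A_1$ are regular and compactly supported in $y$. Put $Q=1+\min(t^2,r^{-2})$. Since $d\ge3$, \eqref{eq:patch} shows that the sum of $J_0e^{-cr^2}Q$ over the patches is bounded. So it suffices to prove
\begin{equation}\label{eq:goal}
\Big\|\int D_x^k\A\,dy\Big\|_{1/2}\lesssim Q\,\delta(\delta+t^{-c})\,w .
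\end{equation}
Expand $D_x^k\A$ as in Lemma \ref{lem:chain}, and call $n$ the order of a factor $\Phi^{[n]}$.

\textbf{Case 1: every factor has order at most $k$.} The term contains $\eps$ or at least one factor, so it carries a power of $\delta$. Taking the H\"older seminorm raises the order of one factor by $\frac12$, or differentiates the regular coefficient at bounded cost. Apply \eqref{eq:moments}. If only one factor contributes a positive power of $N$, the exponent is at most $k-\frac32-m$. Otherwise it is at most $(k+\frac12-2m)_+$, which is smaller. These terms are therefore $O(\delta wt^2N^{-2})=O(\delta wt^{-1/10})$.

\textbf{Case 2: a factor has order $n\in\{k+1,k+2\}$.} This factor has absorbed at least $k-1$ of the $k$ derivatives, and each of them has contracted it with $D_x\zeta(s)$. Singling out two of these contractions, we write the term as
\begin{equation}\label{eq:topterm}
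\delta_n\int_0^t\omega(s)\,\mathsf B(s)\cdot\Phi^{[n]}(s)\big[D_x\zeta(s),D_x\zeta(s)\big]\,ds,\qquad\delta_{k+1}=1,\quad\delta_{k+2}=\delta .
\end{equation}
Here we have identified the dual of $L^1_\omega$ with $\omega L^\infty$. The factor $\delta_{k+2}$ is present because order $k+2$ arises only when all derivatives fall on the argument $\Phi^{[2]}$ of $\A_0$ or $\A_1$, which leaves the prefactor $\eps$ or $\Phi^{[1]}$. All other factors have order at most $3$. So by \eqref{eq:moments} and $m>5$, the map $b\mapsto\mathsf B\in L^\infty$ is bounded in $C^3$.

Split each of the two vectors $D_x\zeta$ into its parts along $e$ and $e^\perp$. The definitions of the norms give
\begin{equation}\label{eq:transv}
\int_0^t\omega|\xi_\perp|\,ds\lesssim Q\|\xi\|_W,\qquad\int_0^t\omega_*|\xi_\perp|\,ds\lesssim Q\|\xi\|_{W_*}.
\end{equation}
Apply this to $D_x\zeta$ and its derivatives. The parts of \eqref{eq:topterm} with a transverse vector are then $O(\delta_nQ|\Phi|_{n+1/2})$ in $C^{1/2}$. The same bound holds for the integral over $[t-1,t]$.

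What remains has the form $\delta_n\int_0^{t-1}\omega\,\mathsf B\cdot(\partial_1^2u)(s,z(s))\,ds$, where $u=\partial^{n-2}\Phi$ and $\mathsf B$ is as before. Let $\xi=\partial_{y_1}\zeta$. By item 2 of Lemma \ref{lem:two} and \eqref{eq:Wstar}, $t\xi_1(s)/(t-s)$ is regular in $L^\infty$ and close to $1$. For any function $u'$,
\[
(\partial_1u')(z)=\xi_1^{-1}\Big(\partial_{y_1}\big[u'(z)\big]-\xi_\perp\cdot(\partial_\perp u')(z)\Big).
\]
Use this with $u'=\partial_1u$ and integrate by parts in $y_1$. Then do the same with $u'=u$. On $[0,t-1]$ we have $\omega t/(t-s)\lesssim\omega_*$, so \eqref{eq:transv} bounds the two terms containing $\xi_\perp$. For the last term we use $\int_0^{t-1}\omega\,t^2(t-s)^{-2}ds\lesssim t^2\log t$. Altogether, the $y$-integral of \eqref{eq:topterm} has $C^{1/2}$ norm at most a constant times
\[
\delta_n\big(Q\,|\Phi|_{n+1/2}+tQ\,|\Phi|_{n-1/2}+t^2\log t\ |\Phi|_{n-3/2}\big).
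\]
By \eqref{eq:topnorms}, this is $O(Q\delta^2w)$ for $n=k+2$ and $O(Q\delta t^{-c}w)$ for $n=k+1$. This proves \eqref{eq:goal}.
\end{proof}

\subsection{Boundedness of the resolvent}\label{sec:res}

\begin{proof}[Proof of Proposition \ref{prop:res}]
Let $\alpha\in\{\nu+2,k+\frac94\}$. By \eqref{eq:free}, $GK(\tau)$ gains at least half a derivative, with norm $O(\jb\tau^{-d-1})$. The formula for $K$ in the proof of Lemma \ref{lem:lin} shows that $GK(\tau)$ is Lipschitz in $\tau$ as a map $C^\alpha\to C^{\alpha-1/2}$. By interpolation it is norm continuous on $C^\alpha$.

For $\operatorname{Re}\lambda\ge0$, the gain of regularity shows that $G\hat K(\lambda)$ is compact on $C^\alpha$ and that its fixed vectors are smooth. By Penrose stability and the Fredholm alternative, $I-G\hat K(\lambda)$ is invertible. The Paley--Wiener theorem (Appendix \ref{app:lit}) now shows that the solution of $\Psi=\Psi_0+GK*\Psi$ satisfies
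\begin{equation}\label{eq:PW}
\|\Psi(t)\|_\alpha\lesssim\sup_{s\le t}\|\Psi_0(s)\|_\alpha .
\end{equation}
Insert the case $\alpha=k+\frac94$ back into the equation. This gives \eqref{eq:PW} for $\alpha=k+\frac52$, and hence the bound in the high norm, since $w_{k+1/2}$ is increasing.

For the low norm let $T\ge1$. The function $(T+t)^d\Psi(t)$ solves the same equation, with source $(T+t)^d\Psi_0(t)$ plus an error. In $C^{\nu+2}$, the error is bounded by $\sup_{s\le t}(T+s)^d\|\Psi(s)\|_{\nu+2}$ times
\[
C\int_0^t\jb{t-s}^{-d-1}\Big(\frac{t-s}{T}+\frac{(t-s)^d}{(T+s)^d}\Big)ds\lesssim\frac1T .
\]
For a large fixed $T$ it is absorbed by the left side of \eqref{eq:PW}.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Monotone equilibria: proof of Theorem \ref{thm:monotone}}\label{sec:monotone}

Put $q(r)=-\mu'(r)/r\ge0$. We may assume $q\not\equiv0$, since otherwise $K=0$. Suppose $u=G\hat K(\lambda)u$ with $u\ne0$; then $u$ has zero mean. Let $\mathsf c(\ell)=\langle u\circ\varphi_{-\ell},u\rangle_{L^2(SM)}$. This function is positive definite, is even by the symmetry $v\mapsto-v$, and decays exponentially. Its spectral density $\mathsf s$ is therefore nonnegative, real analytic and not identically zero. Set
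\[
\mathsf C(\tau)=\int_0^\infty q(r)\,\mathsf c(r\tau)\,r^{d-1}dr=\int_\R e^{i\xi\tau}\mathsf S(\xi)\,d\xi,\qquad\mathsf S(\xi)=\int_0^\infty q(r)\,\mathsf s(\xi/r)\,r^{d-2}dr .
\]
Then $\mathsf C$ is integrable and $\mathsf S$ is even. Moreover $\mathsf S(\xi)>0$ for $\xi\neq0$, because the zeros of $\mathsf s$ are isolated. Since $\langle K(\tau)u,u\rangle=\mathsf C'(\tau)$, pairing $-\Delta u=\hat K(\lambda)u$ with $u$ gives
\[
0<\|\nabla u\|_{L^2}^2=\lambda\int_0^\infty e^{-\lambda\tau}\mathsf C(\tau)\,d\tau-\mathsf C(0).
\]
If $\lambda=0$, the right side is negative. If $\lambda=i\xi\neq0$, its imaginary part is $\pi\xi\mathsf S(\xi)\ne0$. If $\operatorname{Re}\lambda>0$, it equals $-\int\xi^2(\lambda^2+\xi^2)^{-1}\mathsf S(\xi)\,d\xi$, which is negative for real $\lambda$ and is not real otherwise. Each case is a contradiction.\qed

\subsection{Hyperbolic three-manifolds: proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

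Choose a real eigenfunction with $-\Delta u=(1+\xi^2)u$, $\xi>0$ and $\|u\|_{L^2}=1$. On functions on $M$ the operator $\sM_\ell$ is symmetric, and the mean value formula in hyperbolic space reads
\[
\sM_\ell u=4\pi\,\frac{\sin\xi\ell}{\xi\sinh\ell}\,u .
\]
Take $h_0=\eps'u(x)e^{-2a|v|^2}$, so that $\eps\asymp\eps'$. By dominated convergence,
\[
\lim_{t\to\infty}t^3\int_Mu\,\rho[0](t)=\frac{4\pi\eps'}{\xi}\int_0^\infty\frac{\ell^2\sin\xi\ell}{\sinh\ell}\,d\ell=-\frac{2\pi^2\eps'}{\xi}\,\frac{d^2}{d\xi^2}\tanh\frac{\pi\xi}2=:c_1\eps',
\]
and $c_1>0$ by strict concavity of $\tanh$ on $(0,\infty)$. The function $\phi(t)=\int_Mu\,\Phi(t)$ is $O(\jb t^{-3})$ and satisfies
\[
\phi-\mathsf k*\phi=\pm(1+\xi^2)^{-1}\int_Mu\,\big(\rho[0]+\cR[\Phi]\big),
\]
with a scalar kernel $|\mathsf k(\tau)|\lesssim\jb\tau^{-4}$. If $t^3\phi(t)\to0$, the left side is $o(t^{-3})$. By Proposition \ref{prop:frechet}, however, $\sup_t\jb t^3\|\cR[\Phi](t)\|_0=o(\eps')$ as $\eps'\to0$. So for small $\eps'$ the right side is not $o(t^{-3})$. Since $u$ has zero mean, $|\phi|\lesssim\|\nabla\Phi\|_0$, and the theorem follows.\qed

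\appendix
\section{Results from the literature}\label{app:lit}

\begin{enumerate}
\item \emph{Exponential mixing} \cite{Liv}. There is $\sigma_0>0$ such that, for $\psi,\psi'\in C^1(SM)$ with $\int\psi=0$,
\begin{equation}\label{eq:liv}
\Big|\int_{SM}\psi'\cdot\psi\circ\varphi_\ell\Big|\lesssim e^{-\sigma_0|\ell|}\|\psi\|_1\|\psi'\|_1 .
\end{equation}
\item \emph{Riccati equation} \cite{Eb}. Along each unit speed geodesic, $U'+U^2+\sR=0$ has a symmetric solution on the normal bundle, defined for all times and bounded in terms of the curvature. One may take the second fundamental form of the horospheres.
\item \emph{Paley--Wiener theorem} \cite[Theorem 0.7]{Pr}. Let $\mathsf K$ be a Bochner integrable function on $[0,\infty)$ with values in the bounded operators on a Banach space. If $I-\hat{\mathsf K}(\lambda)$ is invertible for all $\operatorname{Re}\lambda\ge0$, then $(I-\mathsf K*)^{-1}=I+\mathsf K_1*$ with $\mathsf K_1$ integrable.
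\item \emph{H\"older spaces}. We use the Schauder estimate, the logarithmic convexity of the norms $\|\cdot\|_\alpha$, and the Littlewood--Paley decomposition in charts. The latter writes $u\in C^\alpha(M)$ as $\sum_{n=1,2,4,\dots}u_n$ with $\|u_n\|_{\alpha'}\lesssim n^{\alpha'-\alpha}\|u\|_\alpha$ for every $\alpha'\ge0$. Since also $\|u_n\|_\alpha\lesssim n^{C}\|u\|_{-2}$, for $0\le\alpha<\alpha'$ there is $\theta\in(0,1)$ with
\begin{equation}\label{eq:interp}
\|u\|_\alpha\lesssim\|u\|_{-2}^\theta\,\|u\|_{\alpha'}^{1-\theta}.
\end{equation}
\end{enumerate}

\section{An auxiliary lemma}

\begin{lemma}\label{lem:aux}
Uniformly in $t\ge1$ and $r\ge0$, if $\|\zeta\|_W\le1$ and $\|\xi\|_{W_*}\le1$, then
\begin{gather}
\sup|\zeta|+\sup\omega|\dot\zeta|+\int_0^t\big(|\dot\zeta|+r|\zeta_\perp|+r\omega|\dot\zeta_\perp|\big)ds\lesssim1,\label{eq:W}\\
\omega_*|\dot\xi|\lesssim1,\qquad|\xi(s)|\lesssim\frac{t-s}t\lesssim\frac{\omega(s)}{\omega_*(s)},\qquad\int_0^tr\omega_*|\dot\zeta||\xi_\perp|\,ds\lesssim1 .\label{eq:Wstar}
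\end{gather}
Moreover, the Dirichlet problem for $L^0\xi=\ddot\xi+r^2\sR(rs)\xi$ has uniformly bounded solution operators $\R^{2d}\times L^1_\omega\to W$ and $\R^d\times L^1_{\omega_*}\to W_*$.
\end{lemma}

\begin{proof}
The bounds without a factor $r$ follow from
\[
t\dot\zeta(s)=\zeta(t)-\zeta(0)+\int_0^ss'\ddot\zeta(s')\,ds'-\int_s^t(t-s')\ddot\zeta(s')\,ds' .
\]
Indeed, $\omega(s)s'\le2t\omega(s')$ for $s'\le s$ and $\omega(s)(t-s')\le2t\omega(s')$ for $s'\ge s$, and the same holds for $\omega_*$.

For the other bounds, treat separately the times within $2/r$ of an endpoint. They form a set of length at most $4/r$, on which $|\zeta|$, $\omega|\dot\zeta|$ and $\omega_*|\dot\zeta||\xi|$ are bounded. Elsewhere $r\omega\ge1$ and $|\dot\zeta|\lesssim r$, which handles the integrals of $r|\zeta_\perp|$ and $r\omega_*|\dot\zeta||\xi_\perp|$. Finally, cover these remaining times by intervals $I$ of length $1/r$. On each, $\omega$ is comparable to a constant and $r\int_I|\dot\zeta_\perp|\lesssim\int_I(|\ddot\zeta_\perp|+r^2|\zeta_\perp|)$.

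Now let $L^0\xi=F$. The first component satisfies $\ddot\xi_1=F_1$. The function $u=|\xi_\perp|$ satisfies $-\ddot u+\lambda_0^2r^2u\le|F|$ in the sense of distributions. By the maximum principle,
\[
u\le u(0)e^{-\lambda_0rs}+u(t)e^{-\lambda_0r(t-s)}+u_1,
\]
where $u_1\ge0$ solves $-\ddot u_1+\lambda_0^2r^2u_1=|F|$ and vanishes at the endpoints. The two exponentials have bounded integrals against $r^2\omega$. Since $\omega$ is positive and concave, $-\int\omega\ddot u_1\ge0$, and so $\lambda_0^2r^2\int\omega u_1\le\int\omega|F|$. The equation then bounds $\ddot\xi$. This estimate gives uniqueness, and hence existence. The proof for $\omega_*$ is the same, with $u(t)=0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BFP} W. Bahsoun, G. Froyland and M. Phalempin. Fixed-point approximation for self-consistent transfer operators with Newton's method. arXiv:2605.08803, 2026.
\bibitem{BLS} W. Bahsoun, C. Liverani and F. M. S\'elley. Globally coupled Anosov diffeomorphisms: statistical properties. \emph{Comm. Math. Phys.} 400, 2023.
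\bibitem{BD} C. Bardos and P. Degond. Global existence for the Vlasov--Poisson equation in 3 space variables with small initial data. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 2, 1985.
\bibitem{Bed} J. Bedrossian. Nonlinear echoes and Landau damping with insufficient regularity. \emph{Tunis. J. Math.} 3, 2021.
\bibitem{BMM16} J. Bedrossian, N. Masmoudi and C. Mouhot. Landau damping: paraproducts and Gevrey regularity. \emph{Ann. PDE} 2, 2016.
\bibitem{BMM18} J. Bedrossian, N. Masmoudi and C. Mouhot. Landau damping in finite regularity for unconfined systems with screened interactions. \emph{Comm. Pure Appl. Math.} 71, 2018.
\bibitem{CHR} Y. Chaubet, D. Han-Kwan and G. Rivi\`ere. Nonlinear chaotic Vlasov equations. arXiv:2407.04426, 2024.
\bibitem{Eb} P. Eberlein. When is a geodesic flow of Anosov type? I. \emph{J. Differential Geom.} 8, 1973.
\bibitem{GY} I. M. Gelfand and A. M. Yaglom. Integration in functional spaces and its applications in quantum physics. \emph{J. Math. Phys.} 1, 1960.
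\bibitem{HNR} D. Han-Kwan, T. T. Nguyen and F. Rousset. Asymptotic stability of equilibria for screened Vlasov--Poisson systems via pointwise dispersive estimates. \emph{Ann. PDE} 7, 2021.
\bibitem{IN} A. D. Ionescu and Q.-H. Nguyen. Nonlinear Landau damping for the unconfined Vlasov--Poisson system in 2D. arXiv:2609.28251, 2026.
\bibitem{IPWW} A. D. Ionescu, B. Pausader, X. Wang and K. Widmayer. Nonlinear Landau damping for the Vlasov--Poisson system in $\R^3$: the Poisson equilibrium. \emph{Ann. PDE} 10, 2024.
\bibitem{Kel} G. Keller. An ergodic theoretic approach to mean field coupled maps. In \emph{Fractal Geometry and Stochastics II}. Birkh\"auser, 2000.
\bibitem{LZ} Z. Lin and C. Zeng. Small BGK waves and nonlinear Landau damping. \emph{Comm. Math. Phys.} 306, 2011.
\bibitem{Liv} C. Liverani. On contact Anosov flows. \emph{Ann. of Math.} 159, 2004.
\bibitem{Luo} Y. Luo. Infinitely many plasma echo cascades and Sobolev norm divergence at the Gevrey-3 threshold. arXiv:2611.25540, 2026.
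\bibitem{MV} C. Mouhot and C. Villani. On Landau damping. \emph{Acta Math.} 207, 2011.
\bibitem{Pr} J. Pr\"uss. \emph{Evolutionary Integral Equations and Applications}. Birkh\"auser, 1993.
\bibitem{Rugh} H. H. Rugh. The correlation spectrum for hyperbolic analytic maps. \emph{Nonlinearity} 5, 1992.
\end{thebibliography}
\end{document}
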